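\documentclass[12pt]{amsart}
\usepackage{fullpage, amsmath, amsthm, amssymb, enumerate, hyperref}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\Zbar{{\overline{\mathbb Z}}}
\def\kbar{{\overline k}}

\DeclareMathOperator{\Isog}{Isog}
\DeclareMathOperator{\Pow}{Pow}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Tate}{Tate}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Definability and decidability for subrings of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every proper subring of $\CC(t)$ with fraction field $\CC(t)$ has undecidable first-order theory. More generally, an integral domain which is not a field is undecidable whenever its fraction field is a function field, over any field of constants. The main new case is the one in which every nonzero ideal contains a nonzero integer, so that $\ZZ$ cannot be recovered by reducing modulo an ideal. There we define $\ZZ$ without parameters by letting elliptic curves degenerate $p$-adically to the multiplicative group. A similar degeneration defines $\ZZ$ from the ring of all algebraic integers and the isogeny relation on $j$-invariants. Consequently, $\CC(t)$ with a predicate for the algebraic integers is undecidable.
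\end{abstract}

\maketitle

\section{Introduction}

\subsection{A motivating example}
Whether the field $\CC(t)$ is decidable has been an open problem since the work of R. Robinson \cite{RRob64}; see \cite{Scanlon, DF26} for its present state. Our starting point is the same problem for all the other rings whose fraction field is $\CC(t)$. Throughout, a ring is called \emph{undecidable} if its first-order theory in the language of rings, with no additional constants, is undecidable.

\begin{theorem}
\label{thm:intro_motivation}
If $R\subsetneq \CC(t)$ is any subring with fraction field $\CC(t)$, then $R$ is undecidable.
\end{theorem}

The first case of this theorem, $R=\CC[t]$, is due to R. Robinson \cite{RRob51}. Denef \cite{Denef78} proved that even Hilbert's Tenth Problem is unsolvable over polynomial rings of characteristic zero. In function fields of characteristic zero, Moret-Bailly \cite{MB05} obtained the same conclusion for semilocal rings of divisors. Moret-Bailly and Shlapentokh \cite{MBS09} then treated all proper holomorphy rings of curves, that is, intersections of valuation rings containing the constants.

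Each of these rings has a nonzero prime ideal whose residue field has characteristic zero. Such an ideal is very useful: once the $n$-th multiple of a point on a conic or an elliptic curve yields a function congruent to $n$, reduction recovers $n$ exactly. A general subring need not have such an ideal.

\begin{remark}
\label{rem:example}
\normalfont
Choose an embedding of abstract fields $\CC(t)\hookrightarrow \CC_p$, and let $\OO$ be the preimage of $\OO_{\CC_p}$. The rings $\OO$ and $\ZZ+p\OO$ both have fraction field $\CC(t)$, and each of their proper quotients is killed by a power of $p$. The residue field $\overline{\mathbb F}_p$ and the value group $\QQ$ of $\OO$ are decidable, so they are no source of undecidability either.
\end{remark}

\subsection{Main results}
By a \emph{function field} we mean a finitely generated extension, of positive transcendence degree, of an arbitrary field. Say that a domain $R$ of characteristic zero is \emph{of arithmetic type} if $R$ is not a field but $R\otimes\QQ$ is a field. The rings in Remark \ref{rem:example} are examples. Our first result defines the integers in this setting.

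\begin{theorem}[Theorem \ref{thm:def_Z}]
\label{thm:intro_def}
If $R$ is a domain of arithmetic type whose fraction field is a function field, then $\ZZ$ is definable in $R$ without parameters.
\end{theorem}

The remaining rings of characteristic zero are handled by a short reduction argument, and positive characteristic is covered by a theorem of Eisentr\"ager and Shlapentokh \cite{ES17}. This gives the following result, which contains Theorem \ref{thm:intro_motivation}.

\begin{theorem}[Theorem \ref{thm:undec}]
\label{thm:intro_undec}
Let $R$ be an integral domain whose fraction field is a function field. If $R$ is not a field, then $R$ is undecidable.
\end{theorem}

The ring $R$ is not required to be Noetherian, to be integrally closed, or to contain the constants. When the constants are algebraically closed, it can even be enough to name a ring consisting of constants. Write $\Zbar$ for the ring of all algebraic integers, and write $\Isog(j,j')$ if the elliptic curves with $j$-invariants $j$ and $j'$ are geometrically isogenous.

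\begin{theorem}[Theorems \ref{thm:def_isog} and \ref{thm:undec_const}]
\label{thm:intro_isog}
Let $k$ be an algebraically closed field of characteristic zero, and let $A\subseteq k$ be a subring of arithmetic type containing $\Zbar$. Then $\ZZ$ is definable in $(k,A,\Isog)$. It is also definable in $(F,A)$ for every function field $F$ of a curve over $k$. In particular, $(\CC(t),\Zbar)$ and $(\CC_p,\OO_{\CC_p},\Isog)$ are undecidable.
\end{theorem}

By contrast, $\Zbar$ alone is decidable by van den Dries \cite{vdD88}. The isogeny relation and the set of CM $j$-invariants are known to be definable in $\CC(t)$, and Pheidas described a strategy for proving the undecidability of $\CC(t)$ from the latter set. Scanlon \cite{Scanlon} recounts this history and proves that $\CC$ with a predicate for the CM $j$-invariants is decidable. Theorem \ref{thm:intro_isog} shows that the isogeny relation does give undecidability once integrality is available.

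\subsection{Proof method: Degenerating to the multiplicative group}
\label{sec:method}
A ring $R$ of arithmetic type carries a definable topology in which $p^n\to 0$ for some prime $p$. The usual congruences then determine an integer only up to a $p$-adically small error. Letting the error tend to zero does not help, because $\ZZ$ is dense in $\ZZ_p$.

We therefore aim first at the set of powers $\{p,p^2,p^3,\dots\}$, which is discrete. The multiplicative group of a function field is too large for a cyclic subgroup to be singled out directly. On a quadratic twist of an elliptic curve, however, the group of \emph{all} rational points can be cyclic up to torsion. We let such twists converge to a nodal cubic and keep the points which persist in the limit. If the Tate parameter is close to a high power of $\alpha$ and the generator is close to $\alpha$, then the whole group stays close to $\pm\alpha^{\ZZ}$. This defines powers well enough to compare the bases $p$ and $p(1+h)$, and we read off the exponent from
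$$
(1+h)^n\equiv 1+nh \pmod{h^2}.
$$
Because $p^n$ is held fixed as $h\to 0$, the exponent is determined exactly.

The use of twists of rank one goes back to Denef \cite{Denef78}, and their construction over an arbitrary curve is due to Moret-Bailly \cite{MB05}. The displayed congruence is classical in this subject. Mazur, Rubin and Shlapentokh \cite{MRS} use it with a universally quantified modulus, as we do, to define $\ZZ$ in rings of algebraic integers.

\subsection{A comparison with existential methods}
Where the theorems of \cite{Denef78, MB05, MBS09} apply, they are stronger than Theorem \ref{thm:intro_undec}, since they concern Hilbert's Tenth Problem. Our definitions express limits and so use universal quantifiers. We make no claim about existential theories.

A ring is also undecidable whenever its fraction field is. This is known for many function fields of characteristic zero, for instance over real or $p$-adic constants \cite{Denef78, KR95, MB05} and in two or more variables over $\CC$ \cite{KR92, Eis04}. Those proofs detect a valuation by means of anisotropic quadratic forms in three or more variables, which do not exist over $\CC(t)$ by Tsen's theorem. Our method asks nothing of the constants, but it does need a proper subring to supply a topology. In particular, the decidability of the field $\CC(t)$ itself is not settled here.

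\section{Localizations and quadratic twists}

Until Section \ref{sec:undec}, all fields have characteristic zero. If $F$ is a function field with transcendence basis $t_1,\dots,t_n$, we may adjoin $t_1,\dots,t_{n-1}$ to the constants and take the relative algebraic closure in $F$. Thus we always write $F=k(C)$, where $C$ is a smooth, projective, geometrically connected curve over $k$. A domain $R$ with fraction field $K$ interprets the pair $(K,R)$ without parameters, so our formulas may quantify over $K$.

\subsection{A useful localization}
If $R$ is of arithmetic type, then some prime number is not a unit in $R$, since otherwise $R=R\otimes\QQ$ would be a field.

\begin{lemma}
\label{lem:local}
Let $R$ be a domain of arithmetic type with fraction field $K$, let $p$ be a prime number which is not a unit in $R$, and set $S=(1+pR)^{-1}R$.
\begin{enumerate}[(a)]
\item The ring $S$ is definable in $(K,R)$ without parameters. Moreover, $1+pS\subseteq S^\times$, $\ZZ_{(p)}\subseteq S$ and $K=S[1/p]$.
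\item There is a non-archimedean absolute value on $K$ with $|p|<1$ and $|s|\leq 1$ for all $s\in S$.
\item The sets $\epsilon S$ for $\epsilon\in K^\times$ form a basis of neighborhoods of $0$ for a Hausdorff field topology on $K$. The sets $p^nS$ for $n\geq 1$ form a basis for the same topology.
\end{enumerate}
\end{lemma}
\begin{proof}
Definability and the inclusion $1+pS\subseteq S^\times$ follow from the definition of $S$. An integer prime to $p$ divides an element of $1+p\ZZ$, so it is a unit in $S$. Hence $K=R\otimes\QQ=S[1/p]$.

Since $0\notin 1+pS$, the prime $p$ is not a unit in $S$. By Chevalley's extension theorem, there is a valuation $v$ of $K$ which is nonnegative on $S$ and has $v(p)>0$. As $K=S[1/p]$, every value of $v$ lies between two integer multiples of $v(p)$. The quotient of the value group by the largest convex subgroup not containing $v(p)$ is therefore archimedean, which gives (b).

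For (c), the equality $K=S[1/p]$ shows that each $\epsilon S$ contains some $p^nS$, and that multiplication is continuous. Inversion is continuous because $(1+p^nS)^{-1}\subseteq 1+p^nS$ for $n\geq 1$. The topology is Hausdorff by (b).
\end{proof}

We call this the \emph{$S$-topology}. Convergence in the $S$-topology implies convergence for $|\cdot|$, but the converse may fail. The absolute value need not be definable and will never appear in a formula. We use it only to show that certain elements do not satisfy our formulas.

\subsection{Twists with no unexpected points}
Let $F=k(C)$. Fix a nonconstant $t\in F$ such that the map $t:C\to\PP^1$ has all geometric ramification indices at most $2$ and is unramified over $0$ and $\infty$. A general pencil of hyperplane sections of $C$ provides such a function.

The following proposition is a variant of Moret-Bailly's theorem on twists \cite{MB05}. We include a proof, following the same plan of monodromy and specialization, in order to have exactly the statement that we need.

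\begin{prop}
\label{prop:twist}
Let $e,e'\in k[x]$ be separable cubics, defining elliptic curves $E:y^2=e(x)$ and $E':y^2=e'(x)$. Let $a,b\in k$ be distinct with $e(a)e(b)\neq 0$, and set
$$
T_\lambda=\frac{a+b\lambda t}{1+\lambda t},\qquad P_\lambda=\big(T_\lambda,\sqrt{e(T_\lambda)}\big)\in E(\overline F).
$$
Every nonzero ideal of $\ZZ$ contains an integer $\lambda\neq 0$ with the following property. If $X,Y\in F$ satisfy $e(T_\lambda)Y^2=e'(X)$, then
$$
\big(X,Y\sqrt{e(T_\lambda)}\big)=\beta(P_\lambda)+\tau
$$
for some homomorphism $\beta:E_\kbar\to E'_\kbar$ and some $\tau\in E'(\kbar)[2]$.
\end{prop}
\begin{proof}
Choose a finitely generated field $k_0\subseteq k$ over which $C,t,e,e',a,b$ are defined, and embed $\overline{k_0}$ in $\CC$.

The function $g=(x-a)/(b-x)$ on $E$ has degree $2$ and is unramified over $0$ and $\infty$. The equation $x=T_\lambda$ is equivalent to $g=\lambda t$, which defines a pencil of ample curves $D_\lambda\subseteq C\times E$ for $\lambda\in\PP^1$. Its base points are the points where $t=g=0$ or $t=g=\infty$. At these points $t,g$, respectively $1/t,1/g$, are local coordinates. The total space of the pencil is therefore the blowup of $C\times E$ at finitely many points. It is smooth and has the same first cohomology as $C\times E$.

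For $\lambda\neq 0,\infty$, the curve $D_\lambda$ is singular only where $t$ and $g$ both ramify, and such a point is a node. The members $D_0=\{g=0\}\cup\{t=\infty\}$ and $D_\infty=\{g=\infty\}\cup\{t=0\}$ are also reduced and nodal. Let $U\subseteq\PP^1$ parametrize the smooth members. For $\lambda\in U(k)$, the curve $D_\lambda$ is geometrically connected, being ample, and has function field $F(\sqrt{e(T_\lambda)})$.

The group $\pi_1(U(\CC))$ is generated by loops around the singular members. By the Picard--Lefschetz formula, these act unipotently on $H^1(D_\lambda(\CC),\QQ)$. A class with finite orbit is fixed by a power of each generator, and hence by the generator itself. The global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{Deligne71} now gives:
\begin{equation}
\label{eq:invariant}
\text{every class with finite monodromy orbit comes from } H^1((C\times E)(\CC),\QQ).
\end{equation}

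Next, fix a prime $\ell$ and let $\Pi$ be the image of the arithmetic fundamental group $\pi_1(U_{k_0})$ in
$$
\GL\big(H^1(D_\lambda(\CC),\ZZ_\ell)\big)\times \GL\big(H^1(E'(\CC),\ZZ_\ell)\big).
$$
This is a compact $\ell$-adic Lie group, so its Frattini subgroup is open \cite[\S10.6]{Serre}. Consequently, for all $\lambda\in U(k_0)$ in a certain Hilbert subset of $k_0$, the homomorphism from the absolute Galois group of $k_0$ to $\Pi$ induced by $\lambda$ is surjective. A Hilbert subset of the finitely generated field $k_0$ contains a Hilbert subset of $\QQ$, and hence infinitely many elements of each nonzero ideal of $\ZZ$; see \cite[Chapter 9]{Lang}. Fix such an integer $\lambda$.

Let $\phi:D_\lambda\to E'$ be a morphism over $\kbar$. The induced homomorphism $\phi_*:\Jac(D_\lambda)\to E'$ is defined over a finite extension of $k_0$, so the map $\phi^*$ on first cohomology commutes with an open subgroup of $\Pi$. Since $\pi_1(U(\CC))$ acts trivially on the cohomology of $E'$, every class in the image of $\phi^*$ has finite monodromy orbit. By \eqref{eq:invariant}, $\phi_*$ kills the identity component of the kernel of $\Jac(D_\lambda)\to\Jac(C)\times E$. By the Lefschetz hyperplane theorem, this last map is surjective on integral first homology, so it is surjective with connected kernel. Therefore
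$$
\phi(c,P)=\gamma(c)+\beta(P)
$$
for a morphism $\gamma:C_\kbar\to E'_\kbar$ and a homomorphism $\beta:E_\kbar\to E'_\kbar$.

Finally, a solution $(X,Y)$ as in the statement defines a morphism $\phi$ with $\phi(c,-P)=-\phi(c,P)$. This forces $2\gamma=0$, so $\gamma$ is a constant $\tau\in E'(\kbar)[2]$.
\end{proof}

\subsection{Elliptic curves near a nodal cubic}
Let $\Omega$ be a complete, algebraically closed, non-archimedean field, and set $\xi(z)=z/(1-z)^2$. We recall Tate's theory; see \cite{Tate} and \cite[Chapter V]{Silverman}.

\begin{theorem}[Tate]
\label{thm:tate}
There are series $a_4,a_6\in q\ZZ[[q]]$ such that, for $q\in\Omega$ with $0<|q|<1$, the elliptic curve $\Tate(q):y^2+xy=x^3+a_4(q)x+a_6(q)$ has the following properties.
\begin{enumerate}[(a)]
\item The reciprocal of its $j$-invariant is given by a series $J(q)\in q+q^2\ZZ[[q]]$.
\item There is a group isomorphism $\Omega^\times/q^\ZZ\to\Tate(q)(\Omega)$ which sends $z\notin q^\ZZ$ to a point with $x$-coordinate $\sum_{m\in\ZZ}\xi(q^mz)-2\sum_{m\geq 1}\xi(q^m)$.
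\item The curves $\Tate(q)$ and $\Tate(q')$ are isogenous if and only if $q^m=(q')^n$ for some positive integers $m$ and $n$.
\end{enumerate}
\end{theorem}

Write $Q(x)\in x+x^2\ZZ[[x]]$ for the compositional inverse of $J$. Since a formula cannot mention power series, we work with the algebraic family
$$
E_\mu:\ y^2=e_\mu(x),\qquad e_\mu(x)=4x^3+x^2-4\mu.
$$
This is obtained from $y^2+xy=x^3-\mu$ by completing the square. The latter equation has invariants $c_4=1$, $c_6=864\mu-1$ and $j=1/(\mu-432\mu^2)$. The curve $E_0$ is nodal, and its smooth locus is the multiplicative group, with $x$-coordinate $\xi$.

\begin{lemma}
\label{lem:limit}
Let $\mu_i\to 0$ in $\Omega$ with $0<|\mu_i|<1$, set $q_i=Q(\mu_i-432\mu_i^2)$, and identify $E_{\mu_i}$ with $\Tate(q_i)$. Suppose that $P_i\in E_{\mu_i}(\Omega)$ and $x(P_i)\to\xi(w)$, where $0<|w|<1$. Then there are elements $z_i\in\Omega^\times$, each representing $P_i$ or $-P_i$, such that $z_i\to w$.
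\end{lemma}
\begin{proof}
Choose $z_i$ representing $\pm P_i$ with $|q_i|^{1/2}\leq|z_i|\leq 1$. Since $\xi(z)=\xi(1/z)$, Theorem \ref{thm:tate}(b) shows that the corresponding $x$-coordinate on $\Tate(q_i)$ is $\xi(z_i)+\eta_i$ with $|\eta_i|\leq|q_i|^{1/2}$. An isomorphism $\Tate(q_i)\to E_{\mu_i}$ multiplies $x+\frac1{12}$ by
$$
\kappa_i=(864\mu_i-1)\,\frac{c_4(\Tate(q_i))}{c_6(\Tate(q_i))},
$$
and $\kappa_i\to 1$. Hence $\xi(z_i)\to\xi(w)$. If $|z|=1$, then $|\xi(z)|\geq 1>|\xi(w)|$, so $|z_i|<1$ for all large $i$. The identity
$$
\xi(z)-\xi(w)=\frac{(z-w)(1-zw)}{(1-z)^2(1-w)^2}
$$
then gives $|z_i-w|=|\xi(z_i)-\xi(w)|\to 0$.
\end{proof}

\section{Defining the integers}

\subsection{A definition from powers}
In this subsection, $R$ is a domain of arithmetic type whose fraction field is a function field $F=k(C)$. Let $p$, $S$ and $|\cdot|$ be as in Lemma \ref{lem:local}, and let $\Omega$ be a complete algebraically closed extension of $(F,|\cdot|)$. All variables in formulas range over $F$.

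\begin{definition}
Let $\Pow(\alpha,w)$ be the formula which says that $\alpha$ and $w$ are nonzero elements of $pS$ and that
\begin{gather*}
\forall\epsilon\neq 0\ \ \exists\delta\neq 0\ \ \forall\mu\in\delta S\ \ \forall T\in\xi(\alpha)+\delta S\\
\exists X\in\xi(w)+\epsilon S\ \ \exists Y\quad e_\mu(T)Y^2=e_\mu(X).
\end{gather*}
\end{definition}

We do not determine this relation completely. It is enough to know that it contains all powers of every base, and little else when the base is an integer.

\begin{lemma}
\label{lem:pow_complete}
If $\alpha\in pS$ is nonzero and $n\geq 1$, then $\Pow(\alpha,\alpha^n)$ holds.
\end{lemma}
\begin{proof}
Multiplication by $n$ on $E_\mu$ has the form $(x,y)\mapsto(f_n(x,\mu),\,y\,g_n(x,\mu))$ with $f_n,g_n\in\QQ(x,\mu)$. Thus
$$
e_\mu(x)\,g_n(x,\mu)^2=e_\mu(f_n(x,\mu)).
$$
The denominators of $f_n$ and $g_n$ divide a power of the squared division polynomial $\Psi_n(x,\mu)$. At $\mu=0$ the same formulas give the $n$-th power map on the smooth locus of $E_0$, and the roots of $\Psi_n(x,0)$ are among $0$ and the numbers $\xi(\zeta)$ with $\zeta^n=1\neq\zeta$. Since $0<|\alpha|<1$, we obtain $\Psi_n(\xi(\alpha),0)\neq 0$ and $f_n(\xi(\alpha),0)=\xi(\alpha^n)$.

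By Lemma \ref{lem:local}(c), both $f_n$ and $g_n$ are defined and continuous near $(\xi(\alpha),0)$ in the $S$-topology. Given $\epsilon$, we may therefore take $\delta$ to be a high power of $p$, and set $X=f_n(T,\mu)$ and $Y=g_n(T,\mu)$.
\end{proof}

\begin{lemma}
\label{lem:pow_sound}
If $\alpha\in p\ZZ$ and $\Pow(\alpha,w)$ holds, then $w=\pm\alpha^n$ for some $n\geq 1$.
\end{lemma}
\begin{proof}
Set $a=\xi(\alpha)\in\QQ$. For each $i\geq 1$, apply the formula with $\epsilon=p^i$ to obtain $\delta_i$. By shrinking, we may assume that $\delta_i\in p^iS$. Choose $N_i\geq 1$ so large that $\mu_i=\alpha^{2N_i}$ lies in $\delta_iS$ and $e_{\mu_i}(a)\neq 0$. The curve $E_{\mu_i}$ is defined over $\QQ$ and has non-integral $j$-invariant, so its geometric endomorphism ring is $\ZZ$.

Apply Proposition \ref{prop:twist} with $e=e'=e_{\mu_i}$, the given $a$, and any permitted $b\in\QQ$. By continuity, there is an $M$ such that $T_\lambda\in a+\delta_iS$ for all $\lambda\in p^M\ZZ$. Choose $\lambda$ in this ideal as in the proposition, and write $T_i=T_\lambda$ and $P_i=P_\lambda$. Applying the formula to $\mu_i$ and $T_i$, we obtain a point
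$$
P_i'\in\ZZ P_i+E_{\mu_i}[2]\qquad\text{with}\qquad x(P_i')\in\xi(w)+p^iS.
$$

In $\Omega$ we have $\mu_i\to 0$, $x(P_i)\to\xi(\alpha)$ and $x(P_i')\to\xi(w)$. By Lemma \ref{lem:limit}, the points $\pm P_i$ and $\pm P_i'$ have Tate representatives $\alpha_i\to\alpha$ and $z_i\to w$. Moreover $q_i/\alpha^{2N_i}=q_i/\mu_i\to 1$, so $q_i$ has a square root $r_i$ with $r_i/\alpha^{N_i}\to 1$. Put
$$
\rho_i=\max\big(|\alpha_i/\alpha-1|,\ |r_i/\alpha^{N_i}-1|\big),
$$
so that $\rho_i\to 0$.

The $2$-torsion of $\Omega^\times/q_i^\ZZ$ is generated by $-1$ and $r_i$. Hence $z_i$ lies in the subgroup of $\Omega^\times$ generated by $-1$, $\alpha_i$ and $r_i$. When $\rho_i<1$, the ball $\{u:|u-1|\leq\rho_i\}$ is a multiplicative group, and therefore
$$
z_i=\pm\alpha^{n_i}u_i\qquad\text{with } n_i\in\ZZ \text{ and } |u_i-1|\leq\rho_i.
$$
Since $z_i\to w$ and $0<|w|<1$, we have $|\alpha|^{n_i}=|w|$ for all large $i$. Thus $n_i$ is eventually equal to a constant $n\geq 1$, and passing to the limit gives $w=\pm\alpha^n$.
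\end{proof}

We can now recover the exponent by varying the base.

\begin{theorem}
\label{thm:def_Z}
If $R$ is a domain of arithmetic type whose fraction field is a function field, then $\ZZ$ is definable in $R$ without parameters.
\end{theorem}
\begin{proof}
It suffices to show that the following formula $\Nat(c)$ defines the positive integers:
$$
\exists w\ \Big[\Pow(p,w)\ \wedge\ \forall h\in pS\ \ \exists w'\ \big(\Pow(p(1+h),w')\ \wedge\ w'/w\in 1+ch+h^2S\big)\Big].
$$
If $c=n\geq 1$, take $w=p^n$ and $w'=p^n(1+h)^n$. These work by Lemma \ref{lem:pow_complete} and the binomial theorem.

Conversely, suppose that $\Nat(c)$ holds with witness $w$. Lemma \ref{lem:pow_sound} gives $w=\pm p^n$ for some $n\geq 1$. Take $h=p^i$ with $i$ so large that $|h|<|2|$ and $|ch|<|2|$. The corresponding $w'$ satisfies $|w'/w-1|<|2|$. Since $p(1+h)\in p\ZZ$, Lemma \ref{lem:pow_sound} also gives $w'=\pm p^{m}(1+h)^{m}$ for some $m$. Comparing absolute values shows that $m=n$. The two signs agree, because $|-(1+h)^n-1|=|2|$. Consequently
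$$
(1+h)^n\in 1+ch+h^2S,
$$
and hence $c-n\in hS=p^iS$. This holds for all large $i$, while $n$ depends only on $w$. We conclude that $c=n$.
\end{proof}

\begin{remark}
\normalfont
The formula $\Nat$ depends only on the prime $p$, and not on $R$ or $F$.
\end{remark}

\subsection{A definition from isogenies}
We turn to rings of constants. The Tate parameters of isogenous curves are rational powers of one another, so isogeny can play the role that $\Pow$ played above. To produce algebraic witnesses, we use the following special case of a theorem of Moret-Bailly.

\begin{theorem}[Th\'eor\`eme 1.3, \cite{MB89}]
\label{thm:skolem}
Let $V$ be a smooth, geometrically irreducible, quasi-projective variety over $\QQ$, and let $W\subseteq V(\QQ_p)$ be nonempty and open. There is a number field $L$ in which $p$ splits completely and a point of $V(L)$ whose image under every embedding $L\hookrightarrow\QQ_p$ lies in $W$.
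\end{theorem}

\begin{theorem}
\label{thm:def_isog}
Let $k$ be an algebraically closed field of characteristic zero, and let $A\subseteq k$ be a subring of arithmetic type containing $\Zbar$. Then $\ZZ$ is definable in $(k,A,\Isog)$ without parameters.
\end{theorem}
\begin{proof}
Apply Lemma \ref{lem:local} to $A$ and its fraction field $K$ to obtain $p$, $S$ and $|\cdot|$. Let $\Omega$ be a complete algebraically closed extension of $(K,|\cdot|)$, and write $v(x)=\log|x|/\log|p|$.

Let $\Rat(c)$ be the formula, with all variables ranging over $K$, which says the following. There is a nonzero $b\in S$ such that, for every nonzero $\epsilon\in pS$, there are nonzero $x_0,x_1,x_2,y_0,y_1,y_2$ for which the elements $d_i=y_i/x_i-1$ and $d=d_1-d_0$ satisfy:
\begin{enumerate}[(i)]
\item $\Isog(1/x_0,1/x_i)$ and $\Isog(1/y_0,1/y_i)$ for $i=1,2$;
\item $x_0\in\epsilon S$, \ $x_1\in px_0S^\times$ and $x_2\in bx_0S^\times$;
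\item $0\neq d\in\epsilon S$ and $d_0,d_1,d_2\in dS$;
\item $d_2-d_0\in cd+\epsilon dS$.
\end{enumerate}
We claim that $\Rat$ defines a set $X$ with $\{1,2,3,\dots\}\subseteq X\subseteq\QQ$. Granting this, $\QQ$ is the set of quotients of differences of elements of $X$, and $\ZZ$ is definable in $\QQ$ by J. Robinson \cite{JRob49}.

Suppose first that $\Rat(c)$ holds with witness $b$. Take $\epsilon=p^s$ with $s\geq 2$ and choose $x_i,y_i$ accordingly. Then $|x_i|=|y_i|\leq|\epsilon|$ and $|d_i|\leq|d|\leq|\epsilon|$. Set $u_i=Q(y_i)/Q(x_i)$. Since $Q(x)/x\in 1+x\ZZ[[x]]$, we have
$$
|u_i-1-d_i|\leq|y_i-x_i|\leq|\epsilon d|.
$$
The $p$-adic logarithm satisfies $|\log(1+z)-z|\leq|z^2/2|$ for $|z|\leq|p|^2$. It follows that
\begin{equation}
\label{eq:log}
|\log u_i-d_i|\leq|\epsilon d/2|.
\end{equation}

By (i) and Theorem \ref{thm:tate}(c), each ratio $v(x_i)/v(x_0)=v(y_i)/v(y_0)$ is rational. Moreover, this ratio can be written as $n/m$ with both $Q(x_i)^m=Q(x_0)^n$ and $Q(y_i)^m=Q(y_0)^n$, and so $u_i^m=u_0^n$. By (ii), $v(x_1)=v(x_0)+1$ and $v(x_2)=v(x_0)+v(b)$. Hence $v(x_0)$ and $r=v(b)$ are rational. Setting $\theta=(\log u_0)/v(x_0)$, we find that $\log u_i=v(x_i)\theta$ for $i=0,1,2$. Now \eqref{eq:log} gives
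$$
|d-\theta|\leq|\epsilon d/2|\qquad\text{and}\qquad|d_2-d_0-r\theta|\leq|\epsilon d/2|.
$$
Together with (iv), this yields $|c-r|\leq\max(1,|r|)\,|\epsilon/2|$. Since $r$ does not depend on $s$, we conclude that $c=r\in\QQ$.

Conversely, let $c=n\geq 1$ and take $b=p^n$. Every $\epsilon S$ contains some $p^sS$, so it is enough to find witnesses for $\epsilon=p^s$ with $s\geq 1$. Set $(s_0,s_1,s_2)=(s,s+1,s+n)$, and let $Z\subseteq\mathbb A^3_\QQ$ be the closed subvariety with generic point
$$
\big(J(q^{s_0}),J(q^{s_1}),J(q^{s_2})\big)\in\QQ((q))^3.
$$
The modular equations show that $Z$ is a curve, and that every point $(x_0,x_1,x_2)$ of $Z$ with nonzero coordinates satisfies $\Isog(1/x_0,1/x_i)$ for $i=1,2$. The curve $Z$ is geometrically irreducible because $\QQ$ is algebraically closed in $\QQ((q))$.

Substituting $q=p$ and $q=p(1+p^s)$ gives points $(x_i)$ and $(y_i)$ of $Z(\QQ_p)$. Because $J(q)/q\in 1+q\ZZ[[q]]$, they satisfy
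$$
x_i\in p^{s_i}\ZZ_p^\times\qquad\text{and}\qquad d_i\in s_ip^s+p^{2s}\ZZ_p.
$$
Thus (ii)--(iv) hold with $\ZZ_p$ in place of $S$. These conditions are open, and distinct values of $q\in p\ZZ_p$ give distinct points of $Z$. After moving the two values of $q$ slightly, we may therefore assume that both points lie in the smooth locus $Z^{\mathrm{sm}}$.

Apply Theorem \ref{thm:skolem} to $V=Z^{\mathrm{sm}}\times Z^{\mathrm{sm}}$ and the open set on which all coordinates are nonzero and (ii)--(iv) hold over $\ZZ_p$. We obtain elements $x_i,y_i$ of a number field $L$ which satisfy (i), and which satisfy (ii)--(iv) at every prime of $L$ above $p$. An element of $L$ which is integral at all of these primes lies in $\ZZ_{(p)}\Zbar\subseteq S$. Hence (ii)--(iv) hold as stated, and $\Rat(n)$ is true.
\end{proof}

\section{Undecidability}
\label{sec:undec}

We now deduce the results on decidability. We use the standard fact that a structure in a finite language which interprets the ring $\ZZ$, even with parameters, has undecidable first-order theory; see \cite[\S5.5]{Hodges}.

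\subsection{Undecidability for subrings of $F$}
It remains to treat the rings which are not of arithmetic type. Here reduction modulo an ideal is available, as in \cite{Denef78, MB05}. Since we only want a first-order result, no control of ranks is needed: as in \cite{MRS}, we pass from a finitely generated group to its ring of multipliers.

\begin{prop}
\label{prop:geometric}
Let $R$ be a domain whose fraction field is a function field $F=k(C)$ of characteristic zero. If $R\otimes\QQ$ is not a field, then $R$ interprets $\ZZ$ with parameters.
\end{prop}
\begin{proof}
There is a nonzero prime ideal $\mathfrak p\subseteq R$ with $\mathfrak p\cap\ZZ=0$. It contains some $u\notin k$, since the quotients of its nonzero elements fill $F^\times$. The ring $S=(1+uR)^{-1}R$ is definable from $u$ and satisfies $1+uS\subseteq S^\times$, and $S/uS$ surjects onto $R/\mathfrak p$.

The elliptic curve $\mathcal E:y^2=x^3+ux-u$ has nonconstant $j$-invariant $6912u/(4u+27)$. Hence $\mathcal E(F)$ is finitely generated by the Lang--N\'eron theorem \cite[Chapter 6]{Lang}. In the coordinates $z=x/y$ and $w=1/y$, the curve is
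$$
w=z^3+uzw^2-uw^3,
$$
with identity $(0,0)$ and negation $(z,w)\mapsto(-z,-w)$. Let $G$ be the set of solutions in $S^2$.

The chord or tangent through two points $(z_1,w_1),(z_2,w_2)\in G$ has equation $w=\sigma z+\nu$, where
$$
\sigma=\frac{z_1^2+z_1z_2+z_2^2+uw_2^2}{1-uz_1(w_1+w_2)+u(w_1^2+w_1w_2+w_2^2)}\in S,\qquad \nu=w_1-\sigma z_1\in S.
$$
Substituting this line into the curve gives a cubic in $z$ whose leading coefficient lies in $1+uS$ and whose quadratic coefficient lies in $uS$. Therefore the third point of intersection $(z_3,w_3)$ lies in $G$, and $z_1+z_2+z_3\in uS$. It follows that $G$ is a subgroup of $\mathcal E(F)$ and that $(z,w)\mapsto z\bmod uS$ is a homomorphism to the additive group of $S/uS$. Its image $\Lambda$ is definable and finitely generated, and $1\in\Lambda$ because $(1,1)\in G$.

The multiplier ring
$$
B=\{c\in S/uS: c\Lambda\subseteq\Lambda\}
$$
is definable and contained in $\Lambda$, so it is finitely generated as an abelian group. Its image in $R/\mathfrak p$ is therefore an order in a number field. The kernel of $B\to R/\mathfrak p$ is a finitely generated ideal, hence definable with parameters. Thus $R$ interprets this order and its fraction field. By J. Robinson \cite{JRob59}, $\ZZ$ is definable in every number field.
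\end{proof}

\begin{theorem}
\label{thm:undec}
Let $R$ be an integral domain whose fraction field is a function field. If $R$ is not a field, then $R$ is undecidable.
\end{theorem}
\begin{proof}
In characteristic zero, $R$ interprets $\ZZ$: use Theorem \ref{thm:def_Z} if $R\otimes\QQ$ is a field, and Proposition \ref{prop:geometric} otherwise. In positive characteristic, Eisentr\"ager and Shlapentokh \cite{ES17} proved that every function field is undecidable in the language of rings without parameters, and $R$ interprets its fraction field without parameters.
\end{proof}

Since the proof in characteristic zero interprets $\ZZ$, it also applies to subrings which are definable with parameters.

\begin{corollary}
If a function field $F$ is decidable, then no proper subring of $F$ with fraction field $F$ is definable in $F$, even with parameters.
\end{corollary}

\subsection{Undecidability for subrings of $k$}
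To apply Theorem \ref{thm:def_isog}, we need to define the isogeny relation in a function field. For $\CC(t)$ this is explained in \cite[\S3]{Scanlon}, and Proposition \ref{prop:twist} extends it to every curve.

\begin{theorem}
\label{thm:undec_const}
Let $k$ be an algebraically closed field of characteristic zero, let $F=k(C)$ be the function field of a curve, and let $A\subseteq k$ be a subring of arithmetic type containing $\Zbar$. Then $\ZZ$ is definable in $(F,A)$ without parameters. In particular, $(F,A)$ is undecidable.
\end{theorem}
\begin{proof}
If $C$ has genus $g$, then it has no nonconstant map to a curve of genus $g+1$. Hence $k$ is defined in $F$ by the formula $\exists y\ (y^2=x^{2g+3}+1)$.

Let $e,e'\in k[x]$ be separable cubics. We claim that the curves $y^2=e(x)$ and $y^2=e'(x)$ are isogenous if and only if
$$
\forall T\in F\setminus k\ \ \exists X\in F\setminus k\ \ \exists Y\in F\quad e(T)Y^2=e'(X).
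$$
An isogeny has the form $(x,y)\mapsto(f_1(x),yf_2(x))$ with $f_1$ nonconstant, and then $X=f_1(T)$ and $Y=f_2(T)$ are witnesses. If there is no isogeny, Proposition \ref{prop:twist} provides a nonconstant $T$ for which every solution comes from a $2$-torsion point, and so has $X\in k$. This proves the claim. Quantifying over the coefficients of $e$ and $e'$ now defines $\Isog$ on $k$, and Theorem \ref{thm:def_isog} applies.
\end{proof}

For example, a definition of the decidable ring $\Zbar$ in $\CC(t)$ would be enough to show that $\CC(t)$ is undecidable. We do not know whether such a definition exists.

\end{document}
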